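\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}\def\OO{{\mathcal O}}\def\BB{{\mathcal B}}\def\LL{{\mathcal L}}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}
\def\SU{{\rm SU}}\def\PU{{\rm PU}}
\def\Aut{{\rm Aut}}\def\Inn{{\rm Inn}}

\begin{document}

\title{\bf The membership problem for complex hyperbolic lattices and $3\times 3$ matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the subgroup membership problem is undecidable in $\SL_3$ over the Gaussian integers and over the Eisenstein integers. Each of these groups contains a fixed finitely generated subgroup whose membership and conjugacy problems are both undecidable. We find such subgroups in lattices of $\PU(2,1)$, among them two Picard modular groups, a non-arithmetic cocompact lattice, and a cocompact lattice which virtually embeds in $\SU(3)$. They are obtained by tilting the fibre in a semidirect product structure which comes from the Artin group of type $B_3$. By the same method, the membership problem is undecidable in every large cocompact arithmetic lattice of $\PU(n,1)$ and in every group $F_2\rtimes F_n$, for $n\geq 2$.
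\end{abstract}

\section{Introduction}

Let $G$ be a finitely generated group and $H$ a finitely generated subgroup. The \emph{membership problem} for $H$ in $G$ is to decide whether a given word in the generators of $G$ represents an element of $H$. If $G$ consists of matrices over a number field and this problem is undecidable, then it is also undecidable whether a given matrix lies in $H$. We write $F_n$ for the free group of rank $n$, and $F$ for the free group with basis $a,b$. A group is \emph{large} if some finite index subgroup maps onto $F$. We put $\zeta_d=e^{2\pi i/d}$ and $\omega=\zeta_3$.

In 1958, Mihailova \cite{Mih1} found a finitely generated subgroup of $F\times F$ with undecidable membership problem. Miller \cite{Mil1} later obtained undecidability for the conjugacy problem in such a subgroup, and for the problem of recognising generating sets of $F\times F$. Since $F\times F$ embeds in $\SL_4(\Z)$, these results apply to matrices of any size $n\geq 4$. For $n=2$, membership is decidable in the virtually free group $\SL_2(\Z)$. It is also decidable in $\SL_2(\OO)$ when $\OO$ is the ring of integers of an imaginary quadratic field, because this group is virtually a $3$-manifold group \cite{FW}. The case $n=3$ is a long-standing gap (see the surveys \cite{DF,Do}). As far as we know, the problem for $\SL_3(\OO)$ has not been settled for any of these rings.

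There are other sources of undecidability. Rips \cite{Ri} constructed word hyperbolic examples by small cancellation. Very recently, Kazachkov \cite{Kaz} found examples in the right-angled Artin group of every cycle of length at least $5$. This covers the braid group $\BB_4$, which contains the group of the pentagon \cite{Ko}. Representations of that group in $\SL_3(\R)$ have been studied by Wang \cite{Wa}. However, no right-angled Artin group with undecidable membership problem embeds in $\SL_3(\OO)$ for $\OO$ imaginary quadratic, or in a lattice of $\PU(2,1)$ (see Proposition \ref{noraag}). For lattices of $\PU(2,1)$, the closest earlier result that we know is due to Kapovich \cite{Kap1,Kap2}, who showed that many of them have finitely generated subgroups which are not finitely presented.

In this paper we prove that \emph{each of $\SL_3(\Z[i])$, $\SL_3(\Z[\omega])$ and $\SL_3(\Z[\zeta_5])$ contains a finitely generated subgroup with undecidable membership problem and undecidable conjugacy problem} (see Corollary \ref{matrices}). These subgroups lie in lattices of $\SU(2,1)$, so the membership problem for complex hyperbolic lattices is undecidable too, already for fundamental groups of compact complex hyperbolic surfaces. In these lattices one also cannot decide whether a finite set generates a lattice (see Theorem \ref{lattices}). We further prove that membership is undecidable in every large cocompact arithmetic lattice of $\PU(n,1)$, $n\geq 2$ (see Theorem \ref{arith}). We do not settle the cases of $\SL_3(\Z)$ and $\SL_3(\Q)$.

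Our starting point is the work of Crisp and Paris \cite{CP}. They describe the Artin groups of type $B_n$ and $D_n$ as semidirect products of a free group with the braid group $\BB_n$, derive these structures from fibrations, and exploit the fact that the fibration survives when the deleted hyperplanes are restored as an orbifold locus. For type $B_3$, after passing to the pure group and factoring out the centre, there are several such fibrations. In Section \ref{fib} we recall that two of them survive in certain orbifolds which are uniformised by the complex ball.

The new ingredient is in Section \ref{tilt}. The two fibrations give a map from a finite index subgroup onto $F\times F$. This alone proves nothing, since a free group also maps onto $F\times F$: the preimage of Mihailova's subgroup need not be finitely generated. We show that it becomes finitely generated once the diagonal of $F\times F$ is placed sufficiently close to the image of a fibre. The result is a general criterion for group extensions (see Theorem \ref{criterion}).

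In the last section we apply the criterion to the groups $F_2\rtimes F_n$ and to surface bundles with two fibrations.

\section{Two fibrations and the lattices which inherit them}\label{fib}

The material in this section is known. Fibrations of this kind on ball quotients go back to Livn\'e \cite{Li}. They were used in \cite{Kap1} and studied systematically by Deraux \cite{De}.

\subsection{Definition of $p$ and $q$}

Let $\Sigma=\C\setminus\{0,1\}$, and let
\[
M=\{(x,y)\in\Sigma\times\Sigma : x\neq y\}\,,\qquad P=\pi_1(M)\,.
\]
We regard $M$ as the moduli space of five distinct points $(z_1,\dots,z_5)=(0,1,\infty,x,y)$ of $\PP^1$. The group $P$ is the pure braid group on four strings modulo its centre.

The maps $p,q:M\to\Sigma$ given by $p(x,y)=x$ and $q(x,y)=y$ are locally trivial fibrations. Each gives a decomposition $P=F_3\rtimes F_2$, of the kind induced by the decomposition $A(B_3)=F_3\rtimes\BB_3$ of \cite{CP}. Let $N_P=\ker p_*$. This is the fundamental group of a fibre $\C\setminus\{0,1,x\}$, and $q$ restricts on this fibre to the inclusion into $\Sigma$. Thus
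\begin{equation}\label{transverse}
N_P\cong F_3\,,\qquad p_*(N_P)=1\,,\qquad q_*(N_P)=\pi_1(\Sigma)\,.
\end{equation}

Let $\overline M$ be the blow-up of $\PP^1\times\PP^1$ at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. The complement of $M$ in $\overline M$ consists of ten curves $D_{ij}=D_{ji}$. For $\{i,j,l\}=\{1,2,3\}$, the curves $D_{i4}$ and $D_{i5}$ are the strict transforms of $x=z_i$ and $y=z_i$, and $D_{jl}$ is the exceptional curve over $(z_i,z_i)$. The curve $D_{45}$ is the strict transform of the diagonal. Let $\tau_{ij}\in P$ be a meridian of $D_{ij}$.

\subsection{The Deligne--Mostow lattices}

Fix integers $d\geq 3$ and $0<m_1,\dots,m_5<d$ with $\sum m_i=2d$ and $\gcd(d,m_1,\dots,m_5)=1$. Assume that, for all $i\neq j$, the integer $d-m_i-m_j$ is either zero or a positive divisor of $d$. Put
\[
k_{ij}=\frac{d}{d-m_i-m_j}\in\{2,3,\dots\}\cup\{\infty\}\,,\qquad \OO=\Z[\zeta_d]\,.
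\]
Let $\LL$ be the rank one local system of $\OO$-modules on $S=\PP^1\setminus\{z_1,\dots,z_5\}$ with monodromy $\zeta_d^{m_i}$ around $z_i$. The space $H^1(S,\LL\otimes_\OO\C)$ has dimension $3$, and $P$ acts on its projectivisation by monodromy. Let $\Gamma<\PGL_3(\C)$ be the image of $P$.

\begin{thm}[Deligne--Mostow \cite{DM}, \S\S 10--12; see also Thurston \cite{Th}]\label{DMthm}
\

(1) The group $\Gamma$ is a lattice in $\PU(h)\cong\PU(2,1)$, where $h$ is a Hermitian form of signature $(2,1)$ defined over $\Q(\zeta_d)$. It is cocompact if and only if every $k_{ij}$ is finite.

(2) The kernel of $P\to\Gamma$ is the normal closure of the elements $\tau_{ij}^{k_{ij}}$ with $k_{ij}<\infty$.

(3) For $s$ prime to $d$, the conjugate of $h$ under $\zeta_d\mapsto\zeta_d^s$ is definite if and only if the fractional parts of the five numbers $sm_i/d$ have sum $1$ or $4$. The lattice $\Gamma$ is arithmetic if and only if this holds for all such $s\not\equiv\pm1 \pmod d$.
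\end{thm}

Part (2) is the group theoretic form of the uniformisation theorem of \cite{DM}. That theorem identifies the quotient of the ball by $\Gamma$ with the orbifold obtained from $\overline M$ by deleting $D_{ij}$ if $k_{ij}=\infty$, and giving it order $k_{ij}$ otherwise.

We shall use the following four examples. The last column is explained below.
\[
\begin{array}{c|c|c|l|c}
d & (m_1,\dots,m_5) & \OO & \Gamma & (r_1,r_2,r_3)\\ \hline
4 & (2,2,2,1,1) & \Z[i] & \text{not cocompact, arithmetic} & (4,4,4)\\
6 & (3,3,2,2,2) & \Z[\omega] & \text{not cocompact, arithmetic} & (6,6,3)\\
5 & (2,2,2,2,2) & \Z[\zeta_5] & \text{cocompact, arithmetic} & (5,5,5)\\
12 & (6,5,5,4,4) & \Z[\zeta_{12}] & \text{cocompact, not arithmetic} & (6,4,4)
\end{array}
\]
In the last row, non-arithmeticity is seen by taking $s=5$, which gives the sum $(6+1+1+8+8)/12=2$.

\subsection{Passage to the quotient}

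For $\{i,j,l\}=\{1,2,3\}$, put $r_i=\gcd(k_{i4},k_{jl})$, with the convention $\gcd(k,\infty)=k$. Let $\gamma_1,\gamma_2,\gamma_3$ be standard loops in $\Sigma$ around $z_1,z_2,z_3$, and consider the quotient
\[
T=\langle\gamma_1,\gamma_2,\gamma_3\mid \gamma_1^{r_1}=\gamma_2^{r_2}=\gamma_3^{r_3}=\gamma_1\gamma_2\gamma_3=1\rangle
\]
of $\pi_1(\Sigma)$. In each row of the table we have $\sum 1/r_i<1$. So $T$ is a cocompact Fuchsian group, and in particular it is large.

\begin{prop}\label{descent}
Let $\Gamma$ be one of the four lattices of the table. There exist a finitely generated normal subgroup $N$ of $\Gamma$ and epimorphisms $\varphi,\psi:\Gamma\to T$ such that $\varphi(N)=T$ and $\psi(N)=1$.
\end{prop}

\begin{proof}
The map $p$ extends to $\overline M\to\PP^1$. For $\{i,j,l\}=\{1,2,3\}$, its fibre over $z_i$ is the reduced curve $D_{i4}\cup D_{jl}$. So $p_*(\tau_{i4})$ and $p_*(\tau_{jl})$ are conjugate to $\gamma_i$. The four remaining curves $D_{15},\dots,D_{45}$ are sections, so $p_*$ kills their meridians. By the choice of the $r_i$ and Theorem \ref{DMthm}(2), $p_*$ induces an epimorphism $\psi:\Gamma\to T$. Since $m_4=m_5$, the same argument shows that $q_*$ induces an epimorphism $\varphi:\Gamma\to T$. Let $N$ be the image of $N_P$, and apply (\ref{transverse}).
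\end{proof}

\section{Subgroups close to the fibre}\label{tilt}

The model for this section is the theorem of Bieri, Neumann and Strebel \cite{BNS} that, among maps to $\Z$, having finitely generated kernel is an open condition. Bieri and Geoghegan \cite{BG} proved an openness theorem for actions on CAT(0) spaces. Kropholler and Walsh \cite{KW} and Friedl and Vidussi \cite{FV} applied openness to group extensions, perturbing a character of the base by a character which is nontrivial on the fibre. We make a similar perturbation with $F$ in place of $\Z$. The proof is direct and uses none of these results.

\subsection{Mihailova maps}

Let $\Delta$ be the diagonal subgroup of $F\times F$. A \emph{Mihailova map} of a finitely generated group $G$ is an epimorphism $\rho:G\to F\times F$ such that $\rho^{-1}(\Delta)$ is finitely generated. The following is Mihailova's argument \cite{Mih1}.

\begin{lemma}\label{mih}
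Let $\rho$ be a Mihailova map of $G$. From a finite set $R\subset F$ one can compute a finite generating set of a subgroup $H_R<G$ with the following properties.

(i) $H_R$ contains $\ker\rho$, and its index in $G$ is the order of the group $\langle a,b\mid R\rangle$.

(ii) If $\langle a,b\mid R\rangle$ has undecidable word problem, then $H_R$ has undecidable membership problem in $G$.
\end{lemma}

\begin{proof}
Let $M_R$ be the group of pairs $(u,v)\in F\times F$ such that $u=v$ in $\langle a,b\mid R\rangle$, and let $H_R=\rho^{-1}(M_R)$. Then (i) is clear. Fix a homomorphism $\sigma:F\to G$ such that $\rho\sigma(w)=(1,w)$. The group $M_R$ is generated by $\Delta$ and $\{1\}\times R$. Hence $H_R$ is generated by $\sigma(R)$ and a fixed finite generating set of $\rho^{-1}(\Delta)$. Finally, $\sigma(w)\in H_R$ if and only if $w=1$ in $\langle a,b\mid R\rangle$.
\end{proof}

There are finitely presented groups on two generators with undecidable word problem (see \cite{Mil2}). So a group with a Mihailova map has a finitely generated subgroup with undecidable membership problem.

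\begin{thm}\label{criterion}
Let $G$ be a finitely generated group and $N$ a finitely generated normal subgroup. Suppose that there is a homomorphism $\varphi$ from a finite index subgroup $G_1<G$ to a large group $Q$ such that $\varphi(N\cap G_1)$ has finite index in $Q$.

(i) If $G/N$ is large, then every finite index subgroup of $G$ contains a finite index subgroup which has a Mihailova map.

(ii) If $G/N$ contains a free group of rank $2$, then some finitely generated subgroup of $G$ has a Mihailova map.

In either case, $G$ has a finitely generated subgroup with undecidable membership problem.
\end{thm}

\subsection{Tilting the fibre}

We write $|w|$ for the length of $w\in F$ in the basis $a,b$. The proof of Theorem \ref{criterion} needs a substitute for multiplication by a small rational number. This is a surjective virtual endomorphism of $F$ which is contracting, in the language of \cite{Ne}.

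\begin{lemma}\label{slow}
For every $\varepsilon>0$ there exist a finite index subgroup $F'<F$ and an epimorphism $f:F'\to F$ such that $|f(w)|\leq\varepsilon|w|$ for all $w\in F'$.
\end{lemma}

\begin{proof}
Choose an integer $L\geq\max(2,2/\varepsilon)$. Let $Y$ be the labelled oriented graph with vertices $(k,z)$, for $0\leq k\leq L-1$ and $z\in\{a,b\}$, and the following edges. For $k<L-1$ there are an $a$-edge and a $b$-edge from $(k,z)$ to $(k+1,z)$. From $(L-1,z)$ there are an $a$-edge to $(0,z)$ and a $b$-edge to $(0,z')$, where $\{z,z'\}=\{a,b\}$. The graph is connected, and each vertex has one incoming and one outgoing edge with each label. So the labels identify $\pi_1(Y,(0,a))$ with a subgroup $F'$ of index $2L$ in $F$.

Let $\Theta$ be a bouquet of two oriented circles $a,b$, each of length $L$. Send $(k,z)$ to the point reached from the vertex of $\Theta$ by travelling a distance $k+\frac12$ along the circle $z$. Send each edge of $Y$ to the positively oriented path of length $1$ between the images of its ends. Join the vertex of $\Theta$ to the image of $(0,a)$ by the path of length $\frac12$. We obtain a homomorphism $f:F'\to\pi_1(\Theta)=F$.

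We have $f(a^L)=a$ and $f(b^{2L})=ab$, so $f$ is onto. The element $f(w)$ is represented by a loop of length $|w|+1$, while any loop representing it has length at least $L|f(w)|$. Hence $L|f(w)|\leq|w|+1\leq 2|w|$ if $w\neq1$.
\end{proof}

\begin{prop}\label{key}
Let $G$ be a finitely generated group and $N$ a finitely generated normal subgroup. Let $\varphi,\psi:G\to F$ be epimorphisms such that $\varphi(N)=F$ and $\psi(N)=1$. Then there exist a finite index subgroup $F'<F$ and an epimorphism $f:F'\to F$ such that
\[
\rho=(f\circ\varphi,\psi):\varphi^{-1}(F')\longrightarrow F\times F
\]
is a Mihailova map.
\end{prop}

\begin{proof}
Let $K=N\cap\ker\varphi$, a normal subgroup of $G$. Choose a section of $\varphi|_N$ and use it to regard $F$ as a subgroup of $N$, so that $N=K\rtimes F$. Since $N$ is finitely generated, it is generated by $F$ and a finite set $X\subset K$. The subgroup generated by all $wxw^{-1}$, with $w\in F$ and $x\in X$, is normal in $N$, lies in $K$, and together with $F$ generates $N$. It is therefore equal to $K$. Thus $K$ is the increasing union of the finitely generated groups
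\[
K_r=\langle\, wxw^{-1} : x\in X,\ w\in F,\ |w|\leq r\,\rangle\,,\qquad r\geq 0\,.
\]
Note that $wK_rw^{-1}\subset K_{r+|w|}$ for $w\in F$.

Since $G=N\ker\varphi$ and $\psi(N)=1$, we have $\psi(\ker\varphi)=F$. Choose a homomorphism $F\to\ker\varphi$, written $v\mapsto t_v$, such that $\psi(t_v)=v$.

\paragraph{Step 1:} \emph{There is an integer $c\geq1$ such that}
\begin{equation}\label{loss}
K_{r-c|v|}\subset t_vK_rt_v^{-1}\qquad\text{\emph{for all $v\in F$ and $r\geq c|v|$.}}
\end{equation}

Let $t$ range over $t_a^{\pm1},t_b^{\pm1}$, let $z$ range over $a^{\pm1},b^{\pm1}\in N$, and let $x$ range over $X$. The finitely many elements $tzt^{-1}z^{-1}$ and $txt^{-1}$ lie in $K$. Choose $c\geq 1$ so that they all lie in $K_c$.

Let $w=z_1z_2\cdots z_n$ be a reduced word with $n\leq r$, and write $tz_jt^{-1}=\kappa_jz_j$ with $\kappa_j\in K_c$. Then $twt^{-1}=\kappa w$, where
\[
\kappa=\kappa_1\cdot(z_1\kappa_2z_1^{-1})\cdots\big((z_1\cdots z_{n-1})\,\kappa_n\,(z_1\cdots z_{n-1})^{-1}\big)\in K_{r+c}\,.
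\]
Consequently
\[
t(wxw^{-1})t^{-1}=\kappa\cdot w(txt^{-1})w^{-1}\cdot\kappa^{-1}\in K_{r+c}\,.
\]
So $tK_rt^{-1}\subset K_{r+c}$ for all $r\geq0$. By induction on $|v|$ we get $t_v^{-1}K_rt_v\subset K_{r+c|v|}$ for all $r\geq 0$, which is (\ref{loss}).

\medskip

By Lemma \ref{slow}, we may now choose $f:F'\to F$ such that
\begin{equation}\label{half}
c\,|f(w)|\leq\tfrac12|w|\qquad\text{for all }w\in F'\,.
\end{equation}
Define $\rho$ as in the statement. It is onto, because $\rho(w)=(f(w),1)$ for $w\in F'$ and $\rho(t_v)=(1,v)$ for $v\in F$. Let $E=\rho^{-1}(\Delta)$. This group contains $K$, and it contains the element $\widehat w=w\,t_{f(w)}$ for every $w\in F'$.

\paragraph{Step 2:} \emph{$K$ is contained in a finitely generated subgroup $E_0$ of $E$.}

\medskip

Since $F'$ has finite index, there is an integer $\delta\geq 0$ such that, for every $u\in F$, some $w\in F'$ satisfies $|w^{-1}u|\leq\delta$. Put $\ell=3\delta+2$. Let $E_0$ be generated by $K_\ell$ and the elements $\widehat w$ with $w\in F'$ and $|w|\leq4\delta+2$. We prove that $K_r\subset E_0$ by induction on $r\geq\ell$.

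Suppose that $K_r\subset E_0$, and let $u\in F$ have length $r+1$. Let $u_0$ be the prefix of $u$ of length $\ell$, and choose $w\in F'$ with $|w^{-1}u_0|\leq\delta$. Then $|w|\leq\ell+\delta=4\delta+2$. So $\widehat w\in E_0$, and $c|f(w)|\leq2\delta+1$ by (\ref{half}). Moreover,
\[
|w^{-1}u|\leq\delta+(r+1-\ell)=r-2\delta-1\leq r-c|f(w)|\,.
\]
Using (\ref{loss}) we obtain, for every $x\in X$,
\[
uxu^{-1}\in wK_{r-c|f(w)|}w^{-1}\subset\widehat w\,K_r\,\widehat w^{-1}\subset E_0\,.
\]
Hence $K_{r+1}\subset E_0$.

\paragraph{Step 3:} \emph{$E/K$ is finitely generated.}

\medskip

The normal subgroups $N/K\cong F$ and $\overline G=(\ker\varphi)/K$ generate $G/K$ and intersect trivially. So $G/K=F\times\overline G$, the group $\overline G$ is finitely generated, and
\[
E/K=\{(w,y)\in F'\times\overline G : f(w)=\psi(y)\}\,.
\]
This group projects onto both $F'$ and $\overline G$. Choose a finite subset of it whose two projections generate $F'$ and $\overline G$. Since $F$ is finitely presented, the kernel $J$ of $\psi:\overline G\to F$ is the normal closure of finitely many elements $y_j$. Add the elements $(1,y_j)$ to the chosen subset. The subgroup so generated contains $\{1\}\times J$ and projects onto $F'$, so it is all of $E/K$.

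\paragraph{End of proof.} The group $E$ is generated by $E_0$ together with lifts of finitely many generators of $E/K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Every finite index subgroup of $F$ maps onto $F$. In particular, largeness passes to finite index subgroups.

(i) Let $G_0$ have finite index in $G$. The image of $G_0\cap G_1$ in $G/N$ is large. So there exist a finite index subgroup $G_2<G_0\cap G_1$ and an epimorphism $\psi:G_2\to F$ which kills $N\cap G_2$. The group $\varphi(N\cap G_2)$ has finite index in $Q$, so it has a finite index subgroup $Q_1$ which maps onto $F$.

Put $G_3=G_2\cap\varphi^{-1}(Q_1)$ and $N_3=N\cap G_3$. These have finite index in $G$ and $N$ respectively, so they are finitely generated, and $\varphi(G_3)=\varphi(N_3)=Q_1$. Compose $\varphi|_{G_3}$ with an epimorphism $Q_1\to F$, and $\psi|_{G_3}$ with an epimorphism $\psi(G_3)\to F$. Proposition \ref{key} now applies to $G_3$ and $N_3$.

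(ii) Apply (i) to the preimage in $G$ of a rank $2$ free subgroup of $G/N$.

The last assertion follows from Lemma \ref{mih}, since a membership problem which is undecidable in a finitely generated subgroup of $G$ is undecidable in $G$.
\end{proof}

\section{Decision problems for lattices and matrices}

\subsection{The four lattices}

Let $\Gamma$ be one of the lattices of the table in Section \ref{fib}, and $\OO$ the corresponding ring. Each of the four rings is a principal ideal domain, so $H^1(S,\LL)$ modulo torsion is isomorphic to $\OO^3$. An element of $P$, viewed as a mapping class of $S$, carries $\LL$ to an isomorphic local system, and the isomorphism is unique up to a unit. Hence $\Gamma<\GL_3(\OO)/\OO^\times$.

Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\SL_3(\OO)$. The cubes have finite index in $\OO^\times$, so the map $\widetilde\Gamma\to\Gamma$ has image of finite index. Its kernel is finite. Thus $\widetilde\Gamma$ is a finitely generated lattice in $\SU(h)\cong\SU(2,1)$, and each of its torsion free finite index subgroups may also be regarded as a finite index subgroup of $\Gamma$.

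\begin{thm}\label{lattices}
Every finite index subgroup of $\widetilde\Gamma$ contains a torsion free finite index subgroup $G$ with the following properties.

(i) There is a finitely generated subgroup $H<G$ whose membership problem in $G$ and whose conjugacy problem are both undecidable.

(ii) No algorithm decides whether a given finite subset of $G$ generates a lattice.
\end{thm}

\begin{proof}
By Selberg's lemma we may start from a torsion free subgroup, which we view in $\Gamma$. By Proposition \ref{descent}, the group $\Gamma/N$ maps onto the large group $T$, and $\varphi(N)=T$. So Theorem \ref{criterion}(i) provides a finite index subgroup $G$ with a Mihailova map $\rho$.

(i) Take $H=H_R$ as in Lemma \ref{mih}(ii). For the conjugacy problem we use a standard reduction (compare \cite{Mil1,BBMS}). In a discrete subgroup of $\PU(2,1)$, the centraliser of an element of infinite order is virtually nilpotent. So $G\not\cong F\times F$, and $\ker\rho$ is an infinite normal subgroup of the lattice $G$. Its limit set is therefore the whole boundary sphere, and it contains a loxodromic element $\kappa$.

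The centraliser $C$ of $\kappa$ in $G$ is torsion free and acts properly on the axis of $\kappa$, so it is infinite cyclic. Then $\rho(C)$ is a finite subgroup of $F\times F$, whence $C\subset\ker\rho\subset H$. For $g\in G$, the element $g\kappa g^{-1}$ lies in $H$, and a word for it in the generators of $H$ can be found by enumerating words and comparing matrices. It is conjugate to $\kappa$ in $H$ if and only if $g\in HC=H$. So a solution of the conjugacy problem of $H$ would solve its membership problem.

(ii) A subgroup of $G$ is a lattice if and only if it has finite index. By Lemma \ref{mih}(i), an algorithm would decide whether $\langle a,b\mid R\rangle$ is finite. This is impossible by the Adian--Rabin theorem, which holds for presentations on two generators (see \cite[\S3]{Mil2}).
\end{proof}

We write $\SU(n,1;\OO)$ for the subgroup of $\SL_{n+1}(\OO)$ preserving the form $|x_1|^2+\dots+|x_n|^2-|x_{n+1}|^2$.

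\begin{corollary}\label{matrices}
Each of the following groups contains a finitely generated subgroup $H$ such that no algorithm decides whether a given matrix of the group lies in $H$, and such that $H$ has undecidable conjugacy problem:

(1) $\SL_3(\Z[i])$, $\SL_3(\Z[\omega])$ and $\SL_3(\Z[\zeta_5])$;

(2) the Picard modular groups $\SU(n,1;\Z[i])$ and $\SU(n,1;\Z[\omega])$, for $n\geq2$;

(3) the group of matrices in $\SU(3)$ with algebraic entries.
\end{corollary}

\begin{proof}
Part (1) is Theorem \ref{lattices} for the first three rows of the table.

(2) It suffices to treat $n=2$. Hermitian forms over an imaginary quadratic field $k$ are classified by their signature and their determinant modulo norms \cite{La}. Multiplying $h$ by the positive rational number $|\det h|$ changes its determinant to $-(\det h)^4$, and so makes it equivalent to the standard form. Hence $g\widetilde\Gamma g^{-1}$ preserves the standard form for some $g\in\GL_3(k)$. Since $g$ commensurates $\SL_3(\OO)$, it conjugates a finite index subgroup of $\widetilde\Gamma$ into $\SU(2,1;\OO)$. Apply Theorem \ref{lattices} to this subgroup.

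(3) Take $d=5$ and $s=3$ in Theorem \ref{DMthm}(3). The fractional parts have sum $1$, so the corresponding Galois conjugate of $\widetilde\Gamma$ preserves a definite Hermitian form with algebraic coefficients. An algebraic change of basis carries it into $\SU(3)$. Both operations are computable.
\end{proof}

\subsection{Large arithmetic lattices}

For an arithmetic lattice one fibration is enough, because the commensurator supplies a second. We shall use two known facts.

\begin{description}
\item[(F1)] A finitely generated normal subgroup of a cocompact Fuchsian group, or of a free group of finite rank, is trivial or has finite index (see \cite{Gr}).
\item[(F2)] Let $X$ be a compact K\"ahler manifold whose fundamental group maps onto $F$. Then there is a holomorphic map with connected fibres from $X$ onto a curve of genus at least $2$. If the curve is given the orbifold structure defined by the multiple fibres, then $\pi_1(X)$ maps onto its orbifold fundamental group with finitely generated kernel (see \cite{Ca1,Ca2}).
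\end{description}

\begin{thm}\label{arith}
Let $\Lambda$ be a cocompact arithmetic lattice in $\PU(n,1)$, $n\geq2$. If $\Lambda$ is large, then some finite index subgroup of $\Lambda$ has a Mihailova map. In particular, $\Lambda$ has a finitely generated subgroup with undecidable membership problem.
\end{thm}

\begin{proof}
We may assume that $\Lambda$ is torsion free and maps onto $F$. Let $B$ be the unit ball of $\C^n$, and apply (F2) to $X=\Lambda\backslash B$. We obtain an epimorphism $\psi:\Lambda\to Q$ onto a cocompact Fuchsian group, with finitely generated kernel $N$. The fibration lifts to a non-constant $\psi$-equivariant holomorphic map $\eta$ from $B$ to the unit disc.

For $g$ in the commensurator of $\Lambda$, let $\Lambda_g=\Lambda\cap g^{-1}\Lambda g$, and define $\varphi_g:\Lambda_g\to Q$ by $\varphi_g(\gamma)=\psi(g\gamma g^{-1})$. The image of $\varphi_g$ has finite index in $Q$, and $\eta\circ g$ is $\varphi_g$-equivariant. By (F1), the group $\varphi_g(N\cap\Lambda_g)$ is trivial or has finite index in $Q$. If it has finite index for some $g$, then Theorem \ref{criterion}(i) applies. Suppose then that it is trivial for every $g$.

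Let $Y$ be a component of the preimage in $B$ of a fibre over a regular value. The map $\eta$ is constant on $Y$, and its value has trivial stabiliser in $Q$. So the stabiliser of $Y$ in $\Lambda_g$ lies in $N\cap\Lambda_g$. This stabiliser acts cocompactly on $Y$ and leaves $\eta\circ g$ invariant, so $\eta\circ g$ is constant on $Y$ by the maximum principle. The union of the submanifolds $Y$ is dense in $B$, and therefore
\[
d(\eta\circ g)\wedge d\eta=0\,.
\]
The commensurator is dense in $\PU(n,1)$ \cite{Bo}, so this identity holds for all $g\in\PU(n,1)$. At a point where $d\eta\neq0$, the hyperplane $\ker d\eta$ is then invariant under the isotropy group ${\rm U}(n)$. This is impossible for $n\geq2$.
\end{proof}

\subsection{Comparison with right-angled Artin groups}

The next observation shows that our results for lattices, and for $\Z[i]$ and $\Z[\omega]$, cannot be obtained by embedding $F\times F$ or the right-angled Artin groups of \cite{Kaz}.

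\begin{prop}\label{noraag}
Let $G$ be a discrete subgroup of $\PU(n,1)$, or the group $\SL_3(\OO)$ where $\OO$ is the ring of integers of an imaginary quadratic field. Then every right-angled Artin group contained in $G$ is a free product of free abelian groups, and has decidable membership problem.
\end{prop}

\begin{proof}
We show that $G$ does not contain $F\times\Z$. In the first case, centralisers of elements of infinite order are virtually nilpotent. In the second case, let $g\in G$ have infinite order. If all eigenspaces of $g$ have dimension $1$, then its centraliser is abelian. Otherwise $g$ has an eigenspace of dimension $2$, with eigenvalue $\lambda$ say. As a repeated root of the characteristic polynomial, $\lambda$ lies in the quadratic field. It is a unit, hence a root of unity, and so is the remaining eigenvalue $\lambda^{-2}$. So $g$ is not diagonalisable. Its centraliser then preserves the complete flag ${\rm im}(g-\lambda)\subset\ker(g-\lambda)$, and is solvable.

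It follows that the commutation graph of a right-angled Artin subgroup of $G$ has no induced path on three vertices, so it is a disjoint union of complete graphs. Finally, decidability of the membership problem is preserved by free products \cite{Mih2}.
\end{proof}

\section{Extensions of free groups and surface groups}

Kropholler and Walsh \cite{KW} proved that every group $F_2\rtimes F_n$ with $n\geq2$ has a finitely generated subgroup which is not finitely presented. We obtain the algorithmic counterpart from the type $D$ decomposition of \cite{CP}, in the classical case $A(D_3)=\BB_4=F_2\rtimes\BB_3$.

\begin{thm}\label{ext}
In each of the following cases, $G$ has a finitely generated subgroup with undecidable membership problem.

(i) $G=F_2\rtimes F_n$, for any $n\geq2$ and any action of $F_n$ on $F_2$.

(ii) $G$ has two distinct normal subgroups $N$ and $N'$ such that $N$, $N'$, $G/N$ and $G/N'$ are fundamental groups of closed orientable surfaces of genus at least $2$.
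\end{thm}

\begin{proof}
(i) Let $\alpha_1,\alpha_2,\alpha_3$ be the standard generators of $\BB_4$. The map $\BB_4\to\BB_3$ which identifies $\alpha_3$ with $\alpha_1$ has kernel $F_2$. By Dyer, Formanek and Grossman \cite{DFG}, conjugation on this kernel identifies $\BB_4/Z(\BB_4)$ with a subgroup of index $2$ in $\Aut(F_2)$. Thus $P$ is a finite index subgroup of $\Aut(F_2)$.

The group $I=P\cap\Inn(F_2)$ is a finitely generated normal subgroup of $P$, and it contains $\alpha_1^2\alpha_3^{-2}$. Forgetting the fourth string gives an epimorphism $\theta$ from $P$ to the pure braid group on three strings modulo its centre, which is free of rank $2$. We have $\theta(\alpha_1^2\alpha_3^{-2})=\alpha_1^2\neq1$. So $\theta(I)$ has finite index, by (F1).

Now let $N=F_2<G$, and let $\iota:G\to\Aut(F_2)$ be the action by conjugation. The subgroup $G_1=\iota^{-1}(P)$ has finite index in $G$, and $\iota(N\cap G_1)=I$. Theorem \ref{criterion} applies with $\varphi=\theta\circ\iota$.

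(ii) If $N\subset N'$, then $N'/N$ is a finite subgroup of $G/N$ by (F1), and so $N=N'$, a contradiction. Hence the image of $N$ in $G/N'$ is nontrivial, and it has finite index by (F1). Theorem \ref{criterion} applies with $\varphi$ the projection onto $G/N'$.
\end{proof}

\end{document}
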